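# Natural second-order regularity for the $p$-Stokes system and related systems in domains with convex edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Dirichlet problem for systems with $(p,\delta)$-structure which depend on the symmetric gradient, with or without incompressibility. For all $1<p<\infty$, all $\delta\ge0$ and all dimensions we prove the natural regularity $F(Du)\in W^{1,2}$ up to the boundary of an arbitrary convex domain, except possibly near points where the normal jumps by more than a fixed structural amount. The regularity is therefore global in all convex $C^1$ domains and in all convex polyhedra with sufficiently flat corners, with bounds independent of the number of faces. We also show that sharp corners must be excluded for general potentials: in a square, the minimizer of an autonomous, uniformly convex vectorial integral need not belong to $W^{2,2}$.

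## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain. We study the generalized Stokes system
$$-\operatorname{div}S(Du)+\nabla\pi=f,\quad \operatorname{div}u=0\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,\tag{1.1}$$
its unconstrained counterpart
$$-\operatorname{div}S(Du)=f\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,\tag{1.2}$$
and the corresponding evolution problems. Here $Du$ is the symmetric gradient, and $S=\partial W$ is a potential operator with $(p,\delta)$-structure (Definition 2.1). The model is
$$S(Du)=(\delta+|Du|)^{p-2}Du,\qquad 1<p<\infty,\ \delta\ge0.\tag{1.3}$$
We ask whether $F(Du):=(\delta+|Du|)^{(p-2)/2}Du$ belongs to $W^{1,2}(\Omega)$ when $\partial\Omega$ has edges.

This "natural" regularity is the hypothesis behind optimal finite element error estimates [3, 6]. Those estimates are stated on polyhedra, whereas the regularity has been proved for smooth boundaries. For (1.2) it goes back to Seregin and Shilkin [24] for a flat boundary and $p<2$. Berselli and Růžička treated $C^{2,1}$ domains for $p\le2$ in [8], and for $p>2$, $\delta>0$, including the parabolic problem, in [9]. Behn and Diening [4] added the degenerate case, for forces with zero trace.

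For (1.1) with $p\ne2$, the published boundary estimates known to us in three dimensions lose integrability even in smooth domains [5, 7]. One obstacle is that $(\delta+|Du|)^{p-2}$ need not be a Muckenhoupt weight [22]. Recent interior results can be found in [19].

In convex domains, second-order estimates are known for scalar equations and for the $p$-Laplace system with the full gradient [18, 11, 2, 1]. In those cases the boundary integral produced by integration by parts is a pure curvature term. The linear Stokes system in convex polygons and polyhedra is treated in [20, 12]. For general nonlinear systems in non-smooth domains one has differentiability of order about $3/2$ [15, 23].

We prove two results.

* **Regularity (Theorem 3.2).** Suppose that $\Omega$ satisfies an exterior ball condition. Then natural regularity holds for (1.1) and (1.2) wherever the Lipschitz constant of $\partial\Omega$ is below a threshold depending only on $d$, $p$ and the ellipticity constant of $S$. No upper bound on the curvature is needed, and the edges may be dense. This covers $C^{1,1}$ domains, convex $C^1$ domains and, uniformly, all fine convex polyhedral approximations of the latter.
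* **Failure at right angles (Theorem 4.1).** The threshold cannot be removed for general potentials. We construct an autonomous, uniformly convex integrand whose minimizer in a square, with zero boundary values and a bounded force, is not in $W^{2,2}$. This is a nonlinear effect, since linear symmetric systems with constant coefficients are $W^{2,2}$-regular in convex polygons [21, Chapter 8]. The example also gives a counterexample for (1.2) in cubes of dimension $d\ge4$.

The potential in the counterexample is anisotropic. For the particular law (1.3) at sharp edges, for instance in a three-dimensional cube, the question remains open.

### 1.1. Outline of the argument

Let $\Omega$ lie above the graph of a function $g$ with $|\nabla g|\le\beta$, and let $\sigma=S(Du)-\pi I$. Flattening the boundary produces terms containing $\nabla^2g$, which is only a measure on a polyhedron. We therefore keep Cartesian coordinates and multiply the equation by $\sum_{\alpha<d}\partial_\alpha^2u+\beta\,\partial_d^2u$. Apart from cut-off terms, the boundary integrals add up exactly to
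$$-\int\Delta g\,\big(S(Du)\cdot Du-W(Du)\big)\,dx'-\sum_{\alpha<d}\int\sigma e_\alpha\cdot\partial_\alpha\big((\beta+|\nabla g|^2)\,\partial_du\big)\,dx' .$$
Since $S$ has a potential, the first integral has a sign for convex $g$, as in the classical argument of Kadlec and Grisvard [18].

The second integral is a pairing of two traces. We estimate it on Whitney cubes and use the equation to eliminate the pressure, so that no weighted Korn inequality is needed. Finally, each component of the trace of $\nabla u$ has an extension with either small tangential derivatives or a small vertical derivative. This gains a power of $\beta$ and closes the estimate.

**Plan of the paper.** Section 2 contains the pointwise inequalities and the approximation of the operator. Section 3 proves the regularity theorem and its parabolic version. Section 4 constructs the counterexample.

## 2. Potential operators and N-functions

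### 2.1. Notation

We write $x=(x',x_d)$ and $(\nabla u)_{ij}=\partial_ju_i$. The index $\alpha$ runs over $1,\dots,d-1$. Repeated indices $i,j,\alpha$ are summed, while sums over $k$ are written out. The mean over a set $\Delta$ with respect to $y$ is $\langle\cdot\rangle_{y\in\Delta}$.

In Sections 2 and 3, constants $c$ and the constants hidden in $\sim$ depend only on $d$, $p$ and the number $\gamma$ below. We often use
$$\partial_j\partial_ku_i=\partial_jD_{ik}u+\partial_kD_{ij}u-\partial_iD_{jk}u.\tag{2.1}$$

### 2.2. Operators with $(p,\delta)$-structure

**Definition 2.1.** A *weight* is a positive function $a\in C^1((0,\infty))$ such that $ta'(t)/a(t)$ always lies between $0$ and $p-2$. We associate with it
$$\varphi(t)=\int_0^ta(s)s\,ds,\qquad F(P)=a(|P|)^{1/2}P .$$
Let $W\in C^1(\mathbb R^{d\times d}_{\rm sym})\cap C^2(\mathbb R^{d\times d}_{\rm sym}\setminus\{0\})$ and $S=\partial W$, with $W(0)=0$ and $S(0)=0$. We say that $S$ has *$\varphi$-structure with constant $\gamma$* if
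$$\gamma^{-1}a(|P|)|Q|^2\le\partial^2W(P)[Q,Q]\le\gamma\,a(|P|)|Q|^2\qquad(P\neq0).$$
For $a(t)=(\delta+t)^{p-2}$ we speak of *$(p,\delta)$-structure*.

The potential need not be a function of $|P|$. We recall some standard facts [13], [9, Section 2]. The N-function $\varphi$ and its conjugate $\varphi^*$ satisfy the $\Delta_2$-condition, with constants depending only on $p$. Moreover,
$$\begin{gathered}W(P)\sim|F(P)|^2\sim\varphi(|P|)\sim\varphi^*(|S(P)|),\\ |S(P)-S(Q)|\sim a(|Q|+|P-Q|)\,|P-Q|,\\ (S(P)-S(Q))\cdot(P-Q)\sim|F(P)-F(Q)|^2\sim a(|Q|+|P-Q|)\,|P-Q|^2 .\end{gathered}\tag{2.2}$$
The modular Korn inequality [14, Theorem 6.13] and Poincaré's inequality, applied to the extension by zero, give
$$\int_\Omega\varphi(|v|)+\varphi(|\nabla v|)\le C(d,p,\operatorname{diam}\Omega)\int_\Omega\varphi(|Dv|)\qquad\text{if }v=0\text{ on }\partial\Omega .\tag{2.3}$$

In the next two lemmas, $a$ is continuous and positive on $[0,\infty)$.

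**Lemma 2.2.** *Let $\varepsilon\in(0,1)$.*

(a) *For symmetric $P,Q$ and $t\ge0$,*
$$|S(P)-S(Q)|\,t\le\varepsilon|F(P)-F(Q)|^2+c_\varepsilon\,a(|Q|+t)\,t^2.$$

(b) *Put $\Upsilon=\varphi^*$ if $p\le2$, and $\Upsilon(y)=y^2/a(0)$ if $p>2$. For $y,s\ge0$ and $0\le t\le\tau$,*
$$y\tau\le\varepsilon\,a(s+t)\tau^2+c_\varepsilon\big(\Upsilon(y)+\varphi(s)\big).$$

*Proof.* (a) If $t\le\varepsilon'|P-Q|$, the left-hand side is at most $c\varepsilon'|F(P)-F(Q)|^2$ by (2.2). Otherwise use that $r\mapsto a(|Q|+r)r$ is increasing and doubling.

(b) For $p>2$ use $a(s+t)\ge a(0)$. Let $p\le2$. If $\tau\le s$, then $y\tau\le\varphi^*(y)+\varphi(s)$. If $\tau>s$, then $a(s+t)\tau^2\ge a(2\tau)\tau^2\sim\varphi(\tau)$, and Young's inequality applies. ∎

The next lemma will be used for the boundary values of $\nabla u$, which have rank at most one.

**Lemma 2.3.** *Let $V(Z)=a(|Z^{\rm sym}|)^{1/2}Z$. If $Z$ and $\tilde Z$ have rank at most one, then $|Z|\le\sqrt2\,|Z^{\rm sym}|$ and*
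$$a(|Z^{\rm sym}|+|Z-\tilde Z|)\,|Z-\tilde Z|^2\le c\,|V(Z)-V(\tilde Z)|^2 .$$

*Proof.* The first claim follows from $2|Z^{\rm sym}|^2=|Z|^2+(\operatorname{tr}Z)^2$. Put $s=|Z^{\rm sym}|$ and $\tilde s=|\tilde Z^{\rm sym}|$. Then $s+|Z-\tilde Z|\sim\max(s,\tilde s)$, so by symmetry we may assume $s\ge\tilde s$. With $\varkappa=a(\tilde s)^{1/2}-a(s)^{1/2}$ we have
$$a(s)^{1/2}(Z-\tilde Z)=V(Z)-V(\tilde Z)+\varkappa\tilde Z .$$
The symmetric part of this identity and (2.2) give
$$|\varkappa|\tilde s\le c|F(Z^{\rm sym})-F(\tilde Z^{\rm sym})|\le c|V(Z)-V(\tilde Z)|.$$
Since $|\tilde Z|\le\sqrt2\tilde s$, the claim follows. ∎

### 2.3. Approximation of the operator

As in [9, 4], we first work with potentials of quadratic growth. The functions
$$a_n(t)=\Big(\delta+\frac1n+\frac{nt}{n+t}\Big)^{p-2}$$
are weights, and each is bounded above and below. Let $\varphi_n$ and $F_n$ be associated with $a_n$.

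**Lemma 2.4.** *Let $S$ have $(p,\delta)$-structure with constant $\gamma$. There are smooth operators $S_n=\partial W_n$ having $\varphi_n$-structure, with a constant depending only on $d,p,\gamma$, such that $S_n\to S$ locally uniformly.*

*Proof.* Mollify $W$ at scale $1/n$ and subtract the affine Taylor polynomial at $0$. The resulting function $\tilde W$ has Hessian comparable to $(\delta+\frac1n+|P|)^{p-2}$.

Let $\chi$ be smooth, with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. Let $\psi$ be smooth and convex, with $\psi=0$ on $[0,1]$ and $\psi''=1$ on $[2,\infty)$. Set
$$W_n(P)=\chi(|P|/n)\,\tilde W(P)+L\,a_n(n)\,n^2\psi(|P|/n).$$
For $|P|\ge2n$, the Hessian of the first term is bounded by $c\,a_n(n)$, and that of the second is comparable to $L\,a_n(n)$. For $|P|\le2n$ both terms are convex and the first equals $\tilde W$. A large $L=L(d,p,\gamma)$ gives the claim. ∎

## 3. Regularity up to a boundary with convex edges

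A weak solution of (1.2) is a function $u\in W^{1,p}_0(\Omega)$ with $\int S(Du)\cdot Dw=\int f\cdot w$ for all $w\in W_0^{1,p}(\Omega)$. For (1.1), both $u$ and $w$ are required to be solenoidal. For $f\in L^{p'}(\Omega)$ the weak solution exists and is unique. We treat both problems together, with $\pi=0$ in (1.2).

**Definition 3.1.** Let $K_r=(-r,r)^d$ and $0<R\le1$. A point $x_0\in\partial\Omega$ is *$\beta$-flat at scale $R$* if, after a rigid motion taking $x_0$ to $0$,
$$\Omega\cap K_{2R}=\{x\in K_{2R}:x_d>g(x')\},\qquad g(0)=0,\quad\operatorname{Lip}g\le\beta .$$
The domain satisfies the *exterior ball condition with radius $r_0$* if every boundary point lies on the boundary of a ball of radius $r_0$ which is disjoint from $\Omega$.

We allow three classes of data:
$$\begin{array}{lll}
\text{(i)}& p\le2,\ \delta\ge0,\ f\in L^{p'}(\Omega),&\mathcal D=\int_\Omega\varphi^*(|f|);\\[2pt]
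\text{(ii)}& p\ge2,\ \delta>0,\ f\in L^2(\Omega),&\mathcal D=a(0)^{-1}\int_\Omega|f|^2;\\[2pt]
\text{(iii)}& p\ge2,\ \delta\ge0,\ f\in W^{1,p'}(\Omega),&\mathcal D=\int_\Omega\varphi^*(|f|)+\varphi^*(|\nabla f|).
\end{array}$$

**Theorem 3.2.** *For $d\ge2$, $1<p<\infty$ and $\gamma\ge1$ there is $\beta_0=\beta_0(d,p,\gamma)>0$ with the following property. Let $S=\partial W$ have $(p,\delta)$-structure with constant $\gamma$. Let $\Omega$ be a bounded Lipschitz domain satisfying the exterior ball condition with radius $r_0$. Let $u$ be the weak solution of (1.1) or (1.2), with data as in (i), (ii) or (iii).*

*If $x_0\in\partial\Omega$ is $\beta_0$-flat at scale $R$, then $F(Du)\in W^{1,2}(\Omega\cap K_{R/2})$ and*
$$\int_{\Omega\cap K_{R/2}}|\nabla F(Du)|^2\le C\,\mathcal D,\qquad C=C(d,p,\gamma,R,r_0,\operatorname{diam}\Omega).$$
*If every boundary point is $\beta_0$-flat at scale $R$, then $\|F(Du)\|^2_{W^{1,2}(\Omega)}\le C\,\mathcal D$, with the same dependence of $C$.*

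**Remark 3.3.** Let $\Omega$ be any bounded convex domain. Let $\mathcal E$ be the closed set of boundary points having two unit outer normals at distance at least $\beta_0/2$. Normal cones are upper semicontinuous, so every boundary point outside $\mathcal E$ is $\beta_0$-flat at some scale.

Thus natural regularity holds up to $\partial\Omega\setminus\mathcal E$, and it is global if $\mathcal E=\emptyset$. In the plane $\mathcal E$ is finite. If convex polyhedra converge to a convex $C^1$ domain, their normals converge uniformly, so one $R$ and one $C$ serve all but finitely many of them.

**Remark 3.4.** For $p\ge2$, the global estimate, (2.2) and Hölder's inequality give $S(Du)\in W^{1,p'}(\Omega)$, and hence $\pi\in W^{1,p'}(\Omega)$. Together with $F(Du)\in W^{1,2}(\Omega)$, this is the regularity assumed in [6].

### 3.1. The boundary and its approximation

Let $0$ be $\beta$-flat at scale $R$, where $0<\beta\le1/(16\sqrt d)$.

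**Lemma 3.5.** *There are smooth open sets $\Omega_n\Subset\Omega$ which eventually contain every compact subset of $\Omega$, such that for large $n$*
$$\Omega_n\cap K_R=\{x\in K_R:x_d>g_n(x')\},\qquad |g_n|\le \frac R8,\quad|\nabla g_n|\le\beta,\quad\Delta g_n\ge-\frac{4d}{r_0}.$$

*Proof.* Let $\varrho=\operatorname{dist}(\cdot,\mathbb R^d\setminus\Omega)$. In $\Omega$ this function is the infimum of $|x-z|-r_0$ over the centres $z$ of exterior balls. Hence $\nabla^2\varrho\le r_0^{-1}I$ in $\Omega$, in the sense of distributions.

In the part of $\Omega$ close to $\partial\Omega\cap\overline{K_R}$, the function $\varrho$ is non-decreasing in all directions $e$ with $e_d\ge\beta|e'|$. Since $|\nabla\varrho|=1$, we get $|\nabla'\varrho|\le\beta\partial_d\varrho$ and $\partial_d\varrho\ge\frac12$ almost everywhere in that part.

Let $\varrho_n$ be the mollification of $\varrho$ with radius $1/n$. Choose a regular value $t_n\in(2/n,3/n)$ and put $\Omega_n=\{\varrho_n>t_n\}$. On $\partial\Omega_n$ we have $1/n<\varrho<4/n$, so the three inequalities pass to $\varrho_n$ there. Differentiating $\varrho_n(x',g_n(x'))=t_n$ twice gives the claim. ∎

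### 3.2. The approximate problem

Until Section 3.5 we assume $f\in C^\infty(\overline\Omega)$. Let $(u_n,\pi_n)$ solve (1.1) or (1.2) in $\Omega_n$ with the operator $S_n$. The following qualitative fact is known, cf. [5, 7]. We include a proof valid in every dimension.

**Proposition 3.6.** *We have $u_n\in W^{2,2}(\Omega_n)$ and $\pi_n\in W^{1,2}(\Omega_n)$.*

*Proof.* Omit the index $n$ and work on one connected component. Let $Y$ be a smooth vector field tangent to the boundary, with flow $\Psi_t$. The Piola transform $T_tv=(\operatorname{cof}\nabla\Psi_t)^\top v\circ\Psi_t$ is an automorphism of $W^{1,2}_0$. It satisfies
$$\operatorname{div}T_tv=\det\nabla\Psi_t\,(\operatorname{div}v)\circ\Psi_t,\qquad \|\nabla T_tv-(\nabla v)\circ\Psi_t\|_2+\|T_tv-v\|_2=O(t)\|v\|_{1,2}.$$
Since $S$ is Lipschitz, a change of variables gives, for all $w\in W^{1,2}_0$,
$$\int\big(S(DT_tu)-S(Du)\big)\cdot Dw-\int(\pi\circ\Psi_t-\pi)\operatorname{div}w=O(t)\|w\|_{1,2}.$$
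Take $w=T_tu-u$. Strong monotonicity and Korn's inequality yield $\|T_tu-u\|_{1,2}=O(t)$. The mean of $\pi\circ\Psi_t-\pi$ is $O(t)$, so Nečas' inequality yields $\|\pi\circ\Psi_t-\pi\|_2=O(t)$. Hence $\partial_Y\nabla u$ and $\partial_Y\pi$ are in $L^2$.

This gives interior regularity and controls all tangential derivatives. Near the boundary, let $\nu$ be a smooth unit extension of the normal and put $z=\nabla^2u[\nu,\nu]$. The equation shows that $\partial S(Du)[(z\otimes\nu)^{\rm sym}]\nu-\nu\,\partial_\nu\pi\in L^2$.

For (1.2), multiply this expression by $z$. For (1.1), the constraint gives $z\cdot\nu\in L^2$, and we multiply by $z-(z\cdot\nu)\nu$. In both cases ellipticity gives $z\in L^2$, and then $\partial_\nu\pi\in L^2$. ∎

In Sections 3.3 and 3.4 we omit the index $n$. In particular, $\mathcal D$ is formed with $a_n$ and $\varphi_n$. Constants $C$ may also depend on $\beta$, $R$, $r_0$ and $\operatorname{diam}\Omega$, whereas constants $c$ may not. Neither depends on $n$.

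We write $S=S(Du)$, $F=F(Du)$ and $\sigma=S-\pi I$. Testing with $u$ and using (2.3) gives
$$\int_\Omega|F|^2+\varphi(|u|)+\varphi(|\nabla u|)+\varphi^*(|S|)+\varphi^*(|f|)\le C\,\mathcal D.\tag{3.1}$$
Almost everywhere we have
$$\partial_k\sigma\cdot\partial_k\nabla u=\partial_kS\cdot\partial_kDu\sim|\partial_kF|^2\sim a(|Du|)|\partial_kDu|^2 .\tag{3.2}$$
For (1.1) we have $\nabla\pi=\operatorname{div}S+f$. So in both problems there are constant linear maps $L_1,L_2$, bounded in terms of $d$, such that
$$\nabla\sigma=L_1\nabla S+L_2f.\tag{3.3}$$

### 3.3. A boundary identity

Put $m_\alpha=1$ and $m_d=\beta$, and define
$$X(r)^2=\sum_km_k\int_{\Omega\cap K_r}|\partial_kF|^2 .$$
Fix $R/2\le r<r+h\le R$ and abbreviate $X=X(r+h)$. Choose $\zeta\in C_0^\infty(K_{r+h/4})$ with $0\le\zeta\le1$, $\zeta=1$ on $K_r$, and $|\nabla^l\zeta|\le ch^{-l}$ for $l\le3$.

We regard traces on the graph as functions of $x'\in\Gamma:=(-r-\frac h2,r+\frac h2)^{d-1}$. Let $\eta=\nabla g$ and $N=(-\eta,1)$, and let $b$ be the trace of $\partial_du$. Since $u$ vanishes on the graph, the trace of $\nabla u$ is $Z=b\otimes N$. We set
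$$V=V(Z),\qquad \psi=(\beta+|\eta|^2)\,b .$$
With $\{A,B\}_{kj}=\partial_kA\,\partial_jB-\partial_jA\,\partial_kB$, define
$$\mathcal J=\sum_km_k\int_\Omega\{\sigma_{ij},\zeta\partial_ku_i\}_{kj},\qquad\mathcal B=\int_\Omega\{\sigma_{i\alpha},B_i\}_{\alpha d}.$$
Here $B\in W^{1,2}(\Omega)$ is any field supported in $K_R$ with trace $\zeta\psi$. The choice does not matter, because a Jacobian integrates to zero when one of its entries is in $W^{1,2}_0$.

**Proposition 3.7.** *We have*
$$\mathcal J+\mathcal B=-\int_\Gamma\partial_\alpha(\zeta\eta_\alpha)\,\big(S\cdot Du-W(Du)\big)\,dx'\le Ch^{-1}\int_\Gamma|V|^2dx' .\tag{3.4}$$

*Proof.* First let $u$ and $\pi$ be arbitrary smooth functions with $u=0$ on $\partial\Omega$. Let $\bar\partial_\alpha$ denote differentiation of traces with respect to $x_\alpha$, and put $\bar\partial_d=0$. On the graph we have $\partial_k=\bar\partial_k+N_k\partial_d$. The divergence theorem therefore gives, for $H$ supported in $K_R$,
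$$\int_\Omega\{A,H\}_{kj}=\int A\,(N_j\bar\partial_kH-N_k\bar\partial_jH)\,dx' .\tag{3.5}$$
Since $\bar\partial_kN_j=\bar\partial_jN_k$, for each fixed $k$ we have
$$N_j\bar\partial_k(\zeta N_kb_i)-N_k\bar\partial_j(\zeta N_kb_i)=\bar\partial_k(\zeta N_kZ_{ij})-\bar\partial_j(\zeta N_k^2b_i).$$
Multiply by $m_k\sigma_{ij}$, sum and integrate. As $\sum_km_kN_k^2=\beta+|\eta|^2$, we find
$$\mathcal J=-\int\sigma\cdot\bar\partial_\alpha(\zeta\eta_\alpha Z)\,dx'-\int\sigma_{i\alpha}\bar\partial_\alpha(\zeta\psi_i)\,dx' .$$
By (3.5) the last integral is $\mathcal B$, with $B=\zeta(\beta+|\eta|^2)\partial_du$. In the first integral we use $S\cdot\bar\partial_\alpha Z=\bar\partial_\alpha W(Du)$ and integrate by parts. This gives the equality in (3.4), up to the additional term
$$\int\pi\,\bar\partial_\alpha(\zeta\eta_\alpha\operatorname{div}u)\,dx'=\int_\Omega\{\pi,\zeta\eta_\alpha\operatorname{div}u\}_{\alpha d}.$$

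All terms of this identity are continuous on $(W^{2,2}\cap W_0^{1,2})\times W^{1,2}$, where smooth pairs are dense. So it holds for our solution, for which the additional term vanishes.

The inequality follows from $0\le S\cdot Du-W(Du)\le c|V|^2$ and from $\partial_\alpha(\zeta\eta_\alpha)\ge-4d/r_0-c/h$. ∎

This is the only place where second derivatives of $g$ enter the estimates.

### 3.4. Uniform estimates for the second derivatives

Let
$$[A]^2=\int_\Gamma\int_\Gamma\frac{|A(y)-A(z)|^2}{|y-z|^{d}}\,dy\,dz.$$
The usual trace theorem only gives $[F]^2\le c\beta^{-1}X^2$. We need a better power of $\beta$.

**Lemma 3.8.** *For every $\varepsilon\in(0,1)$,*
$$[V]^2\le c\beta^{-1/2}X^2+Ch^{-2}\mathcal D,\qquad h^{-1}\int_\Gamma|V|^2dx'\le\varepsilon X^2+C_\varepsilon h^{-2}\mathcal D .$$

*Proof.* Let $\chi\in C_0^\infty(K_{r+h})$ be a cut-off function equal to $1$ on $K_{r+h/2}$, and put $\nabla_\tau=\nabla'+\eta\,\partial_d$. Use the variables $(x',x_d-g(x'))$, the Fourier transform in $x'$, and the fundamental theorem of calculus in the last variable. For $A\in W^{1,2}(\Omega)$ this gives
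$$[A]^2\le c\,\|\nabla_\tau(\chi A)\|_2\|\partial_d(\chi A)\|_2,\qquad\int_\Gamma|A|^2\le2\|\chi A\|_2\|\partial_d(\chi A)\|_2 .\tag{3.6}$$
Since $|V|\le\sqrt2|F|$ on the graph, the second assertion follows from (3.6) with $A=F$ and from (3.1).

For the first assertion, note that $V^{\rm sym}$ is the trace of $F$. It therefore suffices to treat $F$ and the entries $V_{i\alpha}$. On the graph, $|\partial_\alpha u_i|\le2\beta|Du|$. Hence $V_{i\alpha}$ is the trace of
$$A_{i\alpha}=a(|Du|)^{1/2}\max\big\{-2\beta|Du|,\ \min\{\partial_\alpha u_i,\ 2\beta|Du|\}\big\}.$$
This function satisfies $|A_{i\alpha}|\le|F|$ and
$$|\partial_kA_{i\alpha}|\le a(|Du|)^{1/2}|\partial_k\partial_\alpha u_i|+c\beta|\partial_kF|\le c|\nabla F| .$$

By (2.1), $|\partial_k\partial_\alpha u_i|\le3|\nabla'Du|$ when $i,k<d$. The same bound holds when $i=k=d$, because $\partial_d\partial_\alpha u_d=\partial_\alpha D_{dd}u$. Consequently
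$$|\nabla_\tau F|+\sum_{i<d}|\nabla_\tau A_{i\alpha}|+|\partial_dA_{d\alpha}|\le c\,\big(|\nabla'F|+\beta|\nabla F|\big).$$
So for each of these functions, one factor in the first inequality of (3.6) is at most $cX+Ch^{-1}\mathcal D^{1/2}$. The other factor is at most $c\beta^{-1/2}X+Ch^{-1}\mathcal D^{1/2}$. Young's inequality finishes the proof. ∎

**Lemma 3.9.** *For every $\varepsilon\in(0,1)$,*
$$|\mathcal B|+\sum_k\Big|\int_\Omega f\cdot\partial_k(\zeta\partial_ku)\Big|\le\big(c\varepsilon+c_\varepsilon\beta^{1/2}\big)X^2+C_\varepsilon h^{-2}\mathcal D .$$

*Proof.* **Step 1: choice of $B$.** The identity
$$|\eta|^2b-|\tilde\eta|^2\tilde b=(\eta_\alpha+\tilde\eta_\alpha)(\eta_\alpha b-\tilde\eta_\alpha\tilde b)-(\eta\cdot\tilde\eta)(b-\tilde b)$$
shows that
$$|\psi(y)-\psi(z)|\le c\beta|Z(y)-Z(z)|,\qquad|\psi|\le c\beta|Z| .\tag{3.7}$$
No continuity of the normal is used here.

Extend $g$ to a $\beta$-Lipschitz function on $\mathbb R^{d-1}$. Take a Whitney decomposition of its epigraph [25, Chapter VI] into cubes $Q$ of side $\ell=\ell_Q$. Let $Q^*$ be the usual enlarged cubes, which have bounded overlap, and let $\vartheta_Q\in C_0^\infty(Q^*)$ be the partition of unity.

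Let $\psi_Q$ be the mean of $\psi$ over the projection of $Q$. Let $\Delta_Q\subset\mathbb R^{d-1}$ be a ball of radius $c\ell$ containing the projections of $Q^*$ and of all cubes touching $Q$. Set
$$B=\zeta\sum_{\ell_Q\le c_0h}\vartheta_Q\psi_Q .$$
We fix $c_0=c_0(d)$ so small that $\Delta_Q\subset\Gamma$ and $Q^*\subset K_{r+h/2}$ whenever $\ell_Q\le4c_0h$ and $Q^*$ meets $\operatorname{spt}\zeta$. All sums below run over these cubes.

This is the standard Whitney extension of $\psi\in W^{1/2,2}(\Gamma)$, multiplied by $\zeta$. So $B\in W^{1,2}$ has trace $\zeta\psi$. For every $y\in\Delta_Q$, (3.7) gives on $Q^*$
$$\ell|\nabla B|+\ell^2|\nabla^2B|\le c\beta\,\langle t_1+t_2\rangle_{z\in\Delta_Q},\qquad t_1=|Z(z)-Z(y)|,\quad t_2=\frac\ell h|Z(y)| .\tag{3.8}$$
Indeed, for $\ell\le c_0h/4$ one subtracts $\psi(y)$ from all $\psi_{Q'}$ and uses $\sum\vartheta_{Q'}=1$. For the other cubes, $\ell\sim h$.

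Put $s=|Z(y)^{\rm sym}|$. By Lemma 2.3,
$$a(s+t_1)t_1^2+a(s+t_2)t_2^2\le c\,G_Q(y,z),\qquad G_Q:=|V(z)-V(y)|^2+\frac{\ell^2}{h^2}|V(y)|^2 .$$
A point lies in a bounded number of balls $\Delta_Q$ of each dyadic size. Summing geometric series, we obtain
$$\sum_Q\ell^{d-2}\langle G_Q\rangle_{y,z\in\Delta_Q}\le c\,\mathcal T,\qquad\mathcal T:=[V]^2+h^{-1}\int_\Gamma|V|^2 .\tag{3.9}$$

**Step 2: the stress.** By (3.3), $\mathcal B$ is a linear combination of integrals of the forms $\int\partial_kS_{ij}\,\partial_lB_m$ and $\int f_i\,\partial_lB_m$. For any constants $S^Q_{ij}$,
$$\int\partial_kS_{ij}\,\partial_lB_m=-\sum_Q\int(S_{ij}-S^Q_{ij})\,\partial_k(\vartheta_Q\partial_lB_m).$$
Take for $S^Q$ the trace of $S$ at $y$. Apply (3.8) and Lemma 2.2(a), and average over $y\in\Delta_Q$. The modulus of the integral is then at most
$$c\beta\varepsilon\sum_Q\ell^{-2}\int_{Q^*}\big\langle|F(x)-F(y,g(y))|^2\big\rangle_{y\in\Delta_Q}dx+c_\varepsilon\beta\,\mathcal T .$$

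Insert $F(x',g(x'))$ in the difference. On $Q^*$ we have $\ell\sim x_d-g(x')$. Hardy's inequality on vertical lines and (3.9) bound the sum by $c\int_{\Omega\cap K_{r+h}}|\partial_dF|^2+c\mathcal T$. The stress terms are thus at most $c\varepsilon X^2+c_\varepsilon\beta\mathcal T$. By Lemma 3.8 this has the required form.

**Step 3: the force.** Let $H$ be a component of $B$ or of $\zeta\nabla u$. We claim that
$$\Big|\int f_i\,\partial_kH\Big|\le\varepsilon X^2+C_\varepsilon h^{-2}\mathcal D.$$

Consider cases (i) and (ii). For $\zeta\nabla u$, use (2.1), (3.1) and Lemma 2.2(b) with $s=|Du|$, $t=0$, $\tau=|\nabla Du|$. For $B$, use (3.8) and Lemma 2.2(b) with $t=t_j$ and $\tau=t_j/\ell$. For any $\varepsilon'\in(0,1)$ this gives
$$\int|f||\nabla B|\le\varepsilon'\mathcal T+C_{\varepsilon'}\Big(\mathcal D+\int_\Gamma|V|^2\Big).$$
Choose $\varepsilon'$ small in terms of $\varepsilon$ and $\beta$, and apply Lemma 3.8.

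In case (iii), integrate by parts. On $Q^*$ we have $|B|\le c\langle|Z|\rangle_{\Delta_Q}$. Young's inequality bounds the resulting terms by
$$C\Big(\mathcal D+\int_\Gamma|V|^2+\int_\Gamma\varphi^*(|f|)\Big).$$
The last integral is at most $C\mathcal D$ by the trace theorem in $W^{1,1}$. Lemma 3.8 again gives the claim. ∎

**Proposition 3.10.** *There is $\beta_0=\beta_0(d,p,\gamma)$ such that, for $\beta=\beta_0$,*
$$\int_{\Omega\cap K_{R/2}}|\nabla F|^2\le C\,\mathcal D .$$
*The same estimate holds for every cube $K_R$, with arbitrary centre, contained in $\Omega$.*

*Proof.* Expanding the Jacobians and using $\operatorname{div}\sigma=-f$, we get
$$\mathcal J=\sum_km_k\int\zeta\,\partial_kS\cdot\partial_kDu+\sum_km_k\int f\cdot\partial_k(\zeta\partial_ku)+\sum_km_kI_k,$$
where $I_k=\int\partial_k\sigma_{ij}\,\partial_ku_i\,\partial_j\zeta$.

As is customary in interior estimates (cf. [16]), we write $\partial_ku_i=2D_{ik}u-\partial_iu_k$. Since $u_k\partial_j\zeta\in W^{1,2}_0$, the Jacobian $\{\sigma_{ij},u_k\partial_j\zeta\}_{ki}$ integrates to zero. Using the symmetry of $\sigma$, we obtain
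$$I_k=2\int\partial_k\sigma_{ij}\,D_{ik}u\,\partial_j\zeta+\int f_j\,\partial_k(u_k\partial_j\zeta)+\int\partial_k\sigma_{ij}\,u_k\,\partial_i\partial_j\zeta .$$
By (3.3), the first integrand is bounded by $ch^{-1}(|\nabla F||F|+|f||Du|)$. In the third integral, insert (3.3) and move the derivative off $S$. No boundary term appears, since $u=0$ there. By (3.1),
$$|I_k|\le\varepsilon X^2+C_\varepsilon h^{-3}\mathcal D .$$

Combining this with (3.2), Proposition 3.7 and Lemmas 3.8 and 3.9, we arrive at
$$X(r)^2\le\big(c\varepsilon+c_\varepsilon\beta^{1/2}\big)X(r+h)^2+C_\varepsilon h^{-3}\mathcal D .$$
Choose first $\varepsilon$, and then $\beta=\beta_0$, so that the bracket is at most $\frac12$. By Proposition 3.6, $X(R)<\infty$. The iteration lemma [17, Chapter V, Lemma 3.1] gives $X(R/2)^2\le C\mathcal D$.

For an interior cube we have $\mathcal J=0$, and the same proof applies without boundary terms. ∎

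### 3.5. Passage to the limit

*Proof of Theorem 3.2.* Let $f$ be smooth at first. Since $\varphi_n^*\to\varphi^*$ locally uniformly, the data of the approximate problems satisfy $\limsup\mathcal D_n\le\mathcal D$.

Extend $u_n$ by zero. By (3.1), $u_n$ is bounded in $W_0^{1,\min(p,2)}(\Omega)$, and $S_n(Du_n)$ is bounded in $L^{\min(p',2)}(\Omega)$. By Proposition 3.10, $F_n(Du_n)$ is bounded in $W^{1,2}_{\rm loc}(\Omega)$. Along a subsequence, $u_n$ therefore converges weakly to some $v$, and $F_n(Du_n)$ converges almost everywhere.

Since $F_n^{-1}\to F^{-1}$ locally uniformly, $Du_n\to Dv$ almost everywhere. Fatou's lemma and Korn's inequality give $v\in W^{1,p}_0(\Omega)$. Vitali's theorem gives $S_n(Du_n)\to S(Dv)$ in $L^1(\Omega)$.

Thus $v$ satisfies the weak formulation for smooth, compactly supported test functions, which are solenoidal in the case of (1.1). These are dense, because $\Omega$ is Lipschitz. Hence $v=u$. Proposition 3.10 and weak lower semicontinuity on compact subsets of $\Omega$ give the local estimates.

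For general $f$, choose smooth $f_j\to f$ in the space named in (i), (ii) or (iii). The quantities $\mathcal D$ converge. By (2.2), the corresponding solutions $u^j$ satisfy
$$\|F(Du^j)-F(Du)\|_2^2\le c\int(f_j-f)\cdot(u^j-u)\to0 ,$$
so the estimates pass to the limit. The global statement follows from (3.1) and a covering whose cardinality depends only on $d$, $R$ and $\operatorname{diam}\Omega$. ∎

We close this section with the evolution problem.

**Theorem 3.11.** *Let $p\ge2$ and $\delta>0$, and let $S$ and $\Omega$ be as in the global part of Theorem 3.2. Let $f\in L^2((0,T)\times\Omega)$ and $u_0\in W_0^{1,p}(\Omega)$, with $u_0$ solenoidal in the case of (1.1). Then the problem obtained by adding $\partial_tu$ to the left-hand side of the first equation in (1.1) or (1.2), with $u(0)=u_0$, has a unique solution, and*
$$\int_0^T\|\partial_tu\|_2^2+\delta^{p-2}\|F(Du)\|_{1,2}^2\,dt\le C\Big(\int_\Omega\varphi(|Du_0|)+\int_0^T\|f\|_2^2\,dt\Big).$$

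*Proof.* The problem is the gradient flow of the convex, lower semicontinuous functional $\int W(Du)$ in $L^2$, or in its solenoidal subspace. By [10, Théorème 3.6] it has a unique strong solution, and
$$\int_0^T\|\partial_tu\|_2^2\le2\int_\Omega W(Du_0)+\int_0^T\|f\|_2^2 .$$
Apply Theorem 3.2 in case (ii) at almost every time, with the force $f-\partial_tu$. ∎

## 4. A singular solution in a right angle

**Theorem 4.1.** (a) *There is a 2-homogeneous, uniformly convex $W\in C^{1,1}(\mathbb R^{4\times2})$, smooth away from $0$, and there is $f\in L^\infty((0,1)^2;\mathbb R^4)$, such that the minimizer of $\int W(\nabla u)-f\cdot u$ in $W^{1,2}_0((0,1)^2;\mathbb R^4)$ belongs neither to $W^{2,2}$ nor to $W^{1,\infty}$.*

(b) *For $d\ge4$ there are a potential operator with $(2,0)$-structure and $f\in L^2((0,1)^d)$ such that the solution of (1.2) in $(0,1)^d$ satisfies $F(Du)=Du\notin W^{1,2}$.*

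We identify $\mathbb R^4$ with $\mathbb C^2$. We look for a solution $v$ in the quadrant $(0,\infty)^2$ which vanishes on both sides and is homogeneous of complex degree $\nu=1+\lambda$, with $\operatorname{Re}\lambda<0$.

The quadratic part of $W$ will have oscillating solutions which decay very slowly towards the corner. A small nonlinear term, active only in thin layers along the sides, turns this decay into growth. The notation of this section is independent of Section 3.

### 4.1. The integrand

For large $\mu$ put
$$A=\mu^4,\quad B=\sqrt{(A-\mu^2)(A-\mu^{-2})}-1,\quad\rho=\frac{A-\mu^2}{B+1},\quad k=\frac{A-B}{\mu^2},\quad\kappa=\frac{2\mu^2}{A+B}.$$
The numbers $\kappa$, $1-\rho$, $k-\frac12$ and $\frac{1-\rho}\kappa-\frac12$ are all $O(\mu^{-2})$. For $v=(v_1,v_2)$ let
$$\xi_1=\tfrac\mu2(\partial_1v_1-\partial_2v_2),\qquad\xi_2=\partial_2v_1+\partial_1v_2,\qquad\xi_3=\mu\operatorname{div}v,$$
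$$W_0=k|\xi_1|^2+\tfrac12|\xi_2|^2+\tfrac1{2\kappa}|\xi_3|^2 .$$

Fix $0\le\chi\in C_0^\infty((\frac15,\frac25))$ with $\chi\not\equiv0$, and set
$$\mathcal N(\xi_1,\xi_2)=\chi(|\xi_1/\xi_2|)\,\operatorname{Re}(\xi_1/\xi_2)\,\operatorname{Im}(\bar\xi_1\xi_2).$$
This function is smooth on $\mathbb C^2\setminus\{0\}$ and even in $\xi_1$. Its real gradient $\mathcal N'=(\mathcal N_1,\mathcal N_2)\in\mathbb C^2$ is Lipschitz. It satisfies $\mathcal N'(z\xi)=z\mathcal N'(\xi)$ for $z\in\mathbb C$, and
$$\mathcal N'(\xi)=i\,\chi(\xi_1/\xi_2)\,\frac{\xi_1}{\xi_2}\,(-\xi_2,\xi_1)\qquad\text{for }\xi_1,\xi_2>0 .\tag{4.1}$$

We shall solve the Euler–Lagrange system of $W_0+\theta\mathcal N$ for a small $\theta>0$. This system is invariant under multiplication by complex numbers. It is also invariant under the reflection $\hat v(x_1,x_2)=(v_2,v_1)(x_2,x_1)$.

### 4.2. The solution away from the sides

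The system for $W_0$ consists of $A\partial_1^2v_1+\partial_2^2v_1+(B+1)\partial_1\partial_2v_2=0$ and its mirror image. Put $x=x_1$ and $y=\mu x_2$. By the choice of $B$ and $\rho$, the fields $(1,\mp i\rho/\mu)(y\pm ix)^\nu$ solve it.

Write $y+ix=re^{i\vartheta}$, $\mathsf c=r^\nu\cos\nu\vartheta$ and $\mathsf s=r^\nu\sin\nu\vartheta$. With parameters $m,q\in\mathbb C$ we obtain the solutions
$$w=\mu^{-1}(\mathsf s,-\rho\mathsf c/\mu)+q\mu^{-3}(\mathsf c,\rho\mathsf s/\mu),\qquad v^{\rm out}=w+m\mu^{-\lambda}\hat w .$$

We have $\mathsf s_x=\mathsf c_y=\nu r^\lambda\cos\lambda\vartheta$ and $\mathsf s_y=-\mathsf c_x=\nu r^\lambda\sin\lambda\vartheta$. On the segment $x=1$, $0\le y\le\mu$, the field $v^{\rm out}$ therefore satisfies
$$\xi_1\approx\nu(r^\lambda\cos\lambda\vartheta-m),\qquad\xi_2\approx\nu r^\lambda\sin\lambda\vartheta,\qquad\frac{\xi_3}\kappa\approx\frac\nu2(r^\lambda\cos\lambda\vartheta+m).\tag{4.2}$$
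The errors are $O(\mu^{-1}(1+|r^\lambda|))$, uniformly for bounded $\lambda,m,q$. In addition, as $\mu\to\infty$ with $(x,y)$ fixed and $x>0$,
$$\mu v_1^{\rm out}\to\mathsf s-mx^\nu,\qquad\mu^2v_2^{\rm out}\to-\mathsf c+m\nu x^\lambda y+mqx^\nu .\tag{4.3}$$

### 4.3. The layer

In the sector $0\le t:=y/x\le1$ we use the unknowns $U=\mu v_1$ and $U^*=\mu^2v_2$. Then $\xi_1=\frac12(U_x-U^*_y)$ and $\xi_2=U_y+\mu^{-2}U^*_x$. Put
$$G_1=2k\xi_1+\theta\mathcal N_1,\qquad G_2=\xi_2+\theta\mathcal N_2,\qquad\Sigma=\xi_3/\kappa-G_1/2 .$$
The Euler–Lagrange system becomes
$$\partial_x(G_1+\Sigma)+\partial_yG_2=0,\qquad\mu^{-2}\partial_xG_2+\partial_y\Sigma=0,\qquad U_x+U^*_y=\kappa(\Sigma+G_1/2).\tag{4.4}$$

Restrict a homogeneous solution to $x=1$, and put $\Theta_1=G_2-t(G_1+\Sigma)$ and $\Theta_2=\Sigma-\mu^{-2}tG_2$. The first two equations in (4.4) read
$$\Theta_1'=-\nu(G_1+\Sigma),\qquad\Theta_2'=-\nu\mu^{-2}G_2 .$$

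The definitions of $\Theta_1,\Theta_2$ and the third equation determine $(U',U^{*\prime},\Sigma)$ from $(U,U^*,\Theta_1,\Theta_2)$. Indeed, for $\theta=1/\mu=0$ they reduce to
$$\Sigma=\Theta_2,\qquad U^{*\prime}=tU'-\nu U,\qquad(1+t^2)U'=\Theta_1+t\Theta_2+t\nu U,$$
and for small $\theta$ and $1/\mu$ they are a small Lipschitz perturbation of this linear system.

So (4.4) is a regular system of ordinary differential equations on $[0,1]$. It is smooth where $\xi_2\ne0$ and depends continuously on $1/\mu\ge0$. We solve it backwards from $t=1$, with the Cauchy data of $v^{\rm out}$. Our task is to achieve $U(0)=U^*(0)=0$.

**Lemma 4.2.** *Let $1/\mu=0$. For each small $\theta>0$ there is a small $\omega>0$ such that the following holds for $\lambda=i\omega$. The map $(m,q)\mapsto(U(0),U^*(0))$ has a zero $(m_0,q_0)$ with invertible real derivative. Moreover, $|m_0|<1$, $|m_0-1|<\frac12$, and on $x=1$*
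$$|r^\lambda\cos\lambda\vartheta-m_0|>\tfrac25\,|r^\lambda\sin\lambda\vartheta|\qquad\text{for all }t\ge1 .\tag{4.5}$$

*Proof.* In the limit, (4.2) and (4.4) give $\Sigma=m\nu x^\lambda$ and $(\xi_1,\xi_2)=\nabla U$. Write $m=1+\lambda n$ and $U=\lambda\tilde U$. Then
$$\operatorname{div}\big(\nabla\tilde U+\theta\mathcal N'(\nabla\tilde U)\big)=-m\nu x^{\lambda-1},$$
and by (4.3) the Cauchy data at $t=1$ are those of $(\mathsf s-x^\nu)/\lambda-nx^\nu$. This problem extends smoothly to $\lambda=0$.

For $\lambda=\theta=0$ its solution is $\tilde U=x\log(r/x)+y\vartheta-nx$, so that $\tilde U(0)=-n$. For $n=0$ its gradient is
$$\xi^0(t)=\big(\tfrac12\log(1+t^2),\ \operatorname{arccot}t\big).$$
The ratio $\xi^0_1/\xi_2^0$ increases from $0$ and exceeds $0.44$ at $t=1$. In particular, $\mathcal N$ vanishes near the Cauchy data. By the implicit function theorem, the condition $\tilde U(0)=0$ defines a smooth function $n(\lambda,\theta)$ with $n(0,0)=0$.

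Differentiate with respect to $\theta$ at $\lambda=\theta=n=0$, and write $\partial_\theta\tilde U=x\,h(t)$. With $\Xi=\mathcal N'(\xi^0)$, which is compactly supported in $(0,1)$, we get
$$(1+t^2)h''=t\,\Xi_1'-\Xi_2',\qquad h(1)=h'(1)=0 .$$
Consequently
$$\partial_\theta n(0,0)=h(0)=\int_0^1th''\,dt=\int_0^1\frac{(1-t^2)\,\Xi_2-2t\,\Xi_1}{(1+t^2)^2}\,dt .$$
By (4.1) this is a positive multiple of $i$. So for small $\theta>0$, the number $n_0=n(0,\theta)$ satisfies $\operatorname{Im}n_0>0$ and $|n_0|<\frac1{40}$.

Put $m_0=1+i\omega\,n(i\omega,\theta)$. Then
$$|m_0|=1-\omega\operatorname{Im}n_0+O(\omega^2)<1$$
for small $\omega>0$. The value $U(0)$ does not depend on $q$, and its derivative in $m$ is invertible. By (4.3), $U^*(0)$ equals $mq$ plus a function of $m$. This gives $q_0$ and the invertibility of the derivative.

It remains to prove (4.5). Its left-hand side is at least $1-|m_0|\ge\frac12\omega\operatorname{Im}n_0$, and its right-hand side is at most $\omega/t$. This settles the range $t>2/\operatorname{Im}n_0$. On the remaining compact range, divide by $\omega$ and let $\omega\to0$. The inequality tends to $|\log r-n_0|>\frac25\vartheta$. This holds because $\frac12\log2-\frac1{40}>\frac\pi{10}$. ∎

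### 4.4. Proof of Theorem 4.1

**Step 1: matching.** Fix $\theta$ and $\omega$ as in Lemma 4.2. Let $\lambda$ vary in a small closed disc around $i\omega$, and let $1/\mu\ge0$ be small. The implicit function theorem gives continuous functions $m(\lambda,1/\mu)$ and $q(\lambda,1/\mu)$, close to $m_0$ and $q_0$, for which $U(0)=U^*(0)=0$.

Choose $\log\mu=(2j+1)\pi/\omega$ with a large integer $j$. By Brouwer's theorem there is a solution of
$$\lambda=i\omega+\frac{\log m(\lambda,1/\mu)}{\log\mu}.$$
It satisfies $\mu^\lambda=-m$. Since $|m|<1$, we have $\operatorname{Re}\lambda<0$. Moreover $\lambda\to i\omega$ as $j\to\infty$.

Now $v^{\rm out}=w-\hat w$ is odd under the reflection. Define $v$ as the layer solution for $0\le t\le1$, as $v^{\rm out}$ for $1\le t\le\mu$, and by $v=-\hat v$ above the diagonal $t=\mu$.

**Step 2: $\mathcal N$ is inactive outside the layers.** We show that $|\xi_1|>\frac25|\xi_2|$ for $x=1$ and $1\le t\le\mu$, if $j$ is large. On each fixed interval $[1,T]$ this follows from (4.2) and (4.5).

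For $t\ge T$, (4.2) gives $\xi_2=O(1/t)$ and $\xi_1=\nu(r^\lambda-m)+O(1/t)$. Note that $|r^\lambda|=|m|^{\log r/\log\mu}$. There are three ranges.

* If $r\le\sqrt\mu$, then $|r^\lambda-m|\ge|m|^{1/2}-|m|$, which is bounded below.
* If $\sqrt\mu\le r\le\mu/2$, then $|r^\lambda-m|\ge c/\log\mu$ with $c>0$ independent of $j$, while $1/t=O(\mu^{-1/2})$.
* If $r\ge\mu/2$, then $|r^\lambda-m|=|m|\,|1+(r/\mu)^\lambda|\ge|m|$, since $\lambda$ is small.

Choosing first $T$ and then $j$ large proves the claim.

Hence $v$ solves the system for $W_0+\theta\mathcal N$ in the whole quadrant and vanishes on both sides. It is smooth on the closed quadrant away from the origin, and $(\xi_1,\xi_2)\ne0$ there. Its gradient is homogeneous of degree $\lambda$, with $-\frac12<\operatorname{Re}\lambda<0$. Near the corner, $v$ is therefore in $W^{1,2}$, but neither in $W^{1,\infty}$ nor in $W^{2,2}$.

**Step 3: proof of (a).** For real planar fields $z$ we have $\det\nabla z=\det Dz+\frac14(\operatorname{curl}z)^2$. So for small $\varepsilon>0$, depending on $\mu$, the quadratic form
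$$\mathcal Q=W_0+\varepsilon\big(\det\nabla\operatorname{Re}v+\det\nabla\operatorname{Im}v\big)$$
is positive definite on $\mathbb R^{4\times2}$ and satisfies $\mathcal Q\ge\frac12W_0$. The added terms are null Lagrangians.

Let $\chi_0$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$W=\mathcal Q+\theta\,\chi_0(\mathcal Q/|\xi_2|^2)\,\mathcal N .\tag{4.6}$$
The last term is 2-homogeneous, smooth away from $0$, and supported where $|\xi_2|^2$ is comparable to $\mathcal Q$. Its Hessian is therefore bounded by $C\theta\mathcal Q$, with $C$ depending only on $\chi$ and $\chi_0$. So $W$ is uniformly convex, provided $\theta$ was chosen small at the outset.

In the layers we have $\xi_3=O(\kappa)|\xi_2|$. Thus, for large $j$ and small $\varepsilon$, we have $\mathcal Q(\nabla v)<|\xi_2|^2$ wherever $|\xi_1|\le\frac25|\xi_2|$. The factor $\chi_0$ does not affect $v$, and $v$ solves the system for $W$.

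Let $\zeta_1$ be a cut-off function equal to $1$ near the corner and supported in the disc of radius $\frac12$. Then $u=\zeta_1v$ solves the Dirichlet problem with a bounded force. By convexity it is the minimizer.

**Step 4: proof of (b).** Let
$$u^0=(\operatorname{Re}v_1,\operatorname{Re}v_2,\operatorname{Im}v_1,\operatorname{Im}v_2,0,\dots,0),$$
regarded as a function on $(0,1)^d$. The entries of $P=Du^0$ give $D\operatorname{Re}v=(P_{ij})_{i,j\le2}$ and $\nabla\operatorname{Im}v=(2P_{i+2,j})_{i,j\le2}$. These formulas define $\xi_1,\xi_2,\xi_3$ and $\det\nabla\operatorname{Im}v$ for an arbitrary symmetric matrix $P$.

Let $P''$ collect the other independent entries of $P$, all of which vanish for $Du^0$. Define $W$ by (4.6), now with
$$\mathcal Q=W_0+\varepsilon\det\nabla\operatorname{Im}v+|P''|^2.$$
As in Step 3, $S=\partial W$ has $(2,0)$-structure and $\operatorname{div}S(Du^0)=0$.

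Put $u=\zeta_1\zeta_2u^0$, where $0\le\zeta_2\in C_0^\infty((0,1)^{d-2})$ is a non-zero function of $(x_3,\dots,x_d)$. Let $\varrho=|(x_1,x_2)|$. Since $\partial S$ is 0-homogeneous and smooth on the sphere,
$$|\partial S(P)-\partial S(Q)|\,|Q|\le C|P-Q| .$$
Near the edge, apply this with $P=Du$ and $Q=\zeta_2Du^0$, and use $|\nabla Du^0|\le C|Du^0|/\varrho$. We obtain
$$|\operatorname{div}S(Du)|\le C\big(|\nabla v|+|v|/\varrho\big)\le C\varrho^{\operatorname{Re}\lambda}.$$
Away from the edge this divergence is bounded. Hence $f=-\operatorname{div}S(Du)$ is in $L^2$, while $Du\notin W^{1,2}$. ∎
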